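\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\disk{\mathbb{D}}
\def\uc{\mathbb{S}}
\def\Uc{\mathcal{U}}
\def\Fc{\mathcal{F}}
\def\Mc{\mathcal{M}}
\def\Xc{\mathcal{X}}
\def\Yc{\mathcal{Y}}
\def\Tc{\mathcal{T}}
\def\rat{\mathrm{Rat}}
\def\bd{\mathrm{Bd}}
\def\hd{\dim_{\mathrm H}}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\om{\omega}
\def\si{\sigma}
\def\vp{\varphi}
\def\ol{\overline}
\def\sm{\setminus}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}
\title[Boundaries of hyperbolic components]
{Dimension of the boundaries of\\ hyperbolic components of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

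\subjclass[2020]{Primary 37F46; Secondary 37F10, 37F35, 37F50}
\keywords{Complex dynamics; hyperbolic component; Hausdorff dimension; capture}

\begin{abstract}
We find the Hausdorff dimension of the boundary of every hyperbolic
component in the space of rational maps of degree $d\ge 2$. If some
attracting cycle attracts more than one critical point, then the boundary
has the same dimension as the entire parameter space. This proves, for
rational maps, Milnor's conjecture that such boundaries are fractal. The
component need not be bounded in the moduli space, and its Julia sets need
not be connected. We also exhibit points at which the full dimension is
attained locally. In the cubic polynomial case, they include the centers of
all Siegel capture components.
\end{abstract}

\maketitle

\section{Introduction}

A rational map is \emph{hyperbolic} if each of its critical orbits converges
to an attracting (possibly superattracting) cycle. Such maps form an open
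subset of the space $\rat_d$ of rational maps of degree $d$, whose connected
components are the \emph{hyperbolic components}. Much is known about the
inner structure of these components, see Rees \cite{ree90} for $d=2$ and
Milnor \cite{mil12} for all components with connected Julia sets.Far less is known about their boundaries. If every critical point has an
attracting cycle of its own, then a map can leave the component only when
some multiplier reaches the unit circle, and the boundary is semi-algebraic.
Milnor \cite{mil14} conjectured that, once a cycle attracts two free critical
points, the boundary is \emph{fractal}: its Hausdorff dimension exceeds its
topological dimension. By Shishikura \cite{shi98} and Tan Lei \cite{tan98},
the bifurcation locus as a whole has full Hausdorff dimension. However, this
says nothing about the boundary of one given component.

For polynomials, there has been considerable progress. Petersen and Tan Lei
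\cite{pt09} described a large part of the boundary of the cubic principal
hyperbolic component. Cao, Wang and Yin \cite{cwy22} computed the dimension
of the boundaries of capture components in certain polynomial families.
Gao, Wang and Wang \cite{gww25} proved the conjecture for all hyperbolic
components of polynomials with connected Julia sets, and showed that the
dimension is in fact full. Their work, like the subsequent paper
\cite{cwy25}, studies the boundary values of the parameterization of a
bounded component by Blaschke products.

A hyperbolic component of $\rat_d$ may be unbounded in the moduli space. If
its Julia sets are disconnected, then it has neither a center nor a Blaschke
parameterization. As far as we know, the question has remained open for
rational maps, even for the bitransitive and capture components in degree
two. In this paper we answer it for all components of $\rat_d$ and all $d$.

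Our starting point is an idea of Blokh, Ch\'eritat, Oversteegen and Timorin
\cite{bcot}. They place a critical orbit of a cubic polynomial exactly on the
attracting fixed point. This relation defines an algebraic curve, which they
follow until the multiplier reaches the unit circle. They arrive at a Siegel
capture polynomial on the boundary of a \emph{prescribed} hyperbolic
component. We show that such curves exist in all relevant components of
$\rat_d$. We then follow them to parabolic maps, make the parabolic cycle
attracting again, and release the captured critical point. A connected piece
of the attracting basin with very large boundary gets copied to the
parameter space, and the copy is attached to the curve. Hence it lies in the
prescribed component.

\section{Detailed statement of the results}

We write $\disk$ for the open unit disk, $\uc$ for the unit circle, and
$J(f)$ for the Julia set of $f$. The boundary of a set $X$ is denoted by
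$\bd(X)$, and its Hausdorff dimension by $\hd X$. The \emph{local dimension}
$\hd(X,x)$ is the infimum of $\hd(X\cap O)$ over all neighborhoods $O$ of
$x$. Note that it is upper semicontinuous in $x$.

Fix $d\ge 2$. The space $\rat_d$ is a complex manifold of real dimension
$4d+2$. The number of attracting cycles is constant on a hyperbolic component
and does not exceed $2d-2$. The component is of \emph{disjoint type} if this
number equals $2d-2$.

\begin{thmA}
Let $\Uc$ be a hyperbolic component of $\rat_d$.
\begin{enumerate}
\item If $\Uc$ is of disjoint type, then $\hd\bd(\Uc)=4d+1$.
\item Otherwise, $\hd\bd(\Uc)=4d+2$.
\end{enumerate}
\end{thmA}

Case (1) is known (cf.\ \cite{mil14}) and is included for completeness. The
boundary of an open set has no interior, so the topological dimension of
$\bd(\Uc)$ is at most $4d+1$. Thus, in case (2), the boundary is fractal. In
the moduli space of rational maps, the two values become $4d-5$ and $4d-4$.

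Case (2) follows from a local statement.

\begin{thmB}
Let $\Uc$ be a hyperbolic component of $\rat_d$ that is not of disjoint type.
For all but finitely many $\om\in\uc$, there is a map $f\in\bd(\Uc)$ such that
\begin{enumerate}
\item a critical orbit of $f$ lands on a cycle of multiplier $\om$;
\item $\hd(\bd(\Uc),f)=4d+2$.
\end{enumerate}
\end{thmB}

Let us now turn to the setting of \cite{bcot}. Let $\Fc\cong\C^2$ be the
space of polynomials $\la z+bz^2+z^3$. A map $f\in\Fc$ is an
\emph{IS-capture polynomial} if it has a Siegel disk around $0$ that meets a
critical orbit. Call it \emph{central} if this critical orbit contains $0$.
By \cite[Theorem A]{bcot}, an IS-capture polynomial lies on the boundary of
exactly one bounded hyperbolic component of $\Fc$.

\begin{thmC}
Let $f\in\Fc$ be a central IS-capture polynomial, and let $\Uc$ be the bounded
hyperbolic component of $\Fc$ with $f\in\bd(\Uc)$. Then $\hd(\bd(\Uc),f)=4$.
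\end{thmC}

All three theorems rest on an estimate at the parameters introduced below.

\begin{dfn}[Parabolic captures]\label{d:pc}
Let $f_t$, $t\in\Tc$, be a holomorphic family of rational maps of degree
$d\ge2$ over a complex manifold. Let $\Uc$ be a component of the set of
hyperbolic parameters. Suppose that, near $t_0\in\Tc$, we are given a periodic
point $a(t)$ of period $p$ and a simple critical point $c(t)$, both
holomorphic in $t$. Let $\la(t)$ be the multiplier of $a(t)$. We call $t_0$ a
\emph{parabolic capture of order $q\ge 2$ for $\Uc$} if the following holds.
\begin{enumerate}
\item The number $\om=\la(t_0)$ is a primitive $q$-th root of unity, and there
are exactly $q$ attracting petals at $a(t_0)$.
\item We have $f_{t_0}^m(c(t_0))=a(t_0)$ for some minimal $m\ge1$. Every other
critical point of $f_{t_0}$ lies in an attracting basin or in the parabolic
basin of the cycle of $a(t_0)$.
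\item The functions $\la$ and $w(t)=f_t^m(c(t))-a(t)$ (computed in any chart)
have independent differentials at $t_0$.
\item There is a holomorphic curve $X(\la)$, parameterized by the multiplier
$\la$ near $\om$, such that $X(\om)=t_0$, $w\circ X=0$, and $X(\la)\in\Uc$
whenever $|\la|<1$.
\end{enumerate}
\end{dfn}

\begin{thm}\label{t:local}
If $t_0$ is a parabolic capture of order $q$ for $\Uc$, then
$$
\hd(\bd(\Uc),t_0)\ge 2\dim_\C\Tc-\frac{2}{q+1}.
$$
\end{thm}

Several ingredients of the proof are borrowed. Raising the dimension by
perturbing a parabolic point is an idea of Shishikura \cite{shi98}, and so is
the transfer of dimension to the parameter plane (Lemma~\ref{l:transfer}). The
use of many petals and the exponent $2q/(q+1)$ are due to McMullen
\cite{mcm00}. Boundaries of basins are compared with boundaries of hyperbolic
components in \cite{pt09,cwy22,gww25}. What we add is the construction of
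parabolic captures for an arbitrary component (Section~\ref{s:curves}), and a
local argument that keeps the transferred set on the boundary of that
component (Section~\ref{s:local}).

\section{Preliminaries to Theorem \ref{t:local}}

\subsection{Hausdorff dimension}
We need three standard facts. The first is a consequence of Bowen's formula,
see \cite{pu10}.

\begin{lem}\label{l:ifs}
Let $B\subset\C$ be a Jordan domain. Let $\vp_1,\dots,\vp_M$, where $M\ge 2$,
be univalent maps on $B$ whose images are pairwise disjoint and lie in a
compact subset of $B$. Then, for every sequence $\mathbf j=(j_1,j_2,\dots)$,
the maps $\vp_{j_1}\circ\dots\circ\vp_{j_n}$ converge to a constant
$x(\mathbf j)$, and distinct sequences give distinct constants. If
$|\vp_j'|\ge\mu>0$ for all $j$, then the set of all points $x(\mathbf j)$ has
Hausdorff dimension at least $\log M/\log(1/\mu)$.
\end{lem}

Recall that a holomorphic map of a disk into a compact subset of this disk has
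a unique fixed point. By Rouch\'e's theorem, the fixed point depends
continuously on the map, and holomorphically on holomorphic parameters.

\begin{lem}[cf.\ \cite{shi98}]\label{l:transfer}
Let $0<\kappa<1$. Consider a collection of holomorphic functions
$\Xi_{\mathbf j}$ on $\disk$ with $|\Xi_{\mathbf j}|\le\kappa$ and with pairwise
disjoint graphs. The set of their fixed points has Hausdorff dimension at least
$\frac{1-\kappa}{1+\kappa}\hd\{\Xi_{\mathbf j}(0)\}_{\mathbf j}$.
\end{lem}

\begin{proof}
For $|\tau|<1/\kappa$, the equation $\xi=\Xi_{\mathbf j}(\tau\xi)$ has a unique
solution $\xi_{\mathbf j}(\tau)$. It is holomorphic in $\tau$. Since the graphs
are disjoint, distinct indices give distinct solutions. Thus we have a
holomorphic motion. By \cite{slo91}, the correspondence
$\xi_{\mathbf j}(1)\mapsto\xi_{\mathbf j}(0)=\Xi_{\mathbf j}(0)$ extends to a
$K$-quasiconformal map of the plane with $K=\frac{1+\kappa}{1-\kappa}$. Such a
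map is locally H\"older with exponent $1/K$.
\end{proof}

\begin{lem}[see {\cite[2.10.25]{fed69}}]\label{l:slices}
Let $E\subset\R^k\times\C$. If $\hd\{w\,|\,(x,w)\in E\}\ge s>0$ for all $x$ in a
nonempty open subset of $\R^k$, then $\hd E\ge k+s$.
\end{lem}

\subsection{Orbits near a perturbed parabolic point}\label{ss:pert}
Let $F_t$ be a holomorphic family of germs fixing $0$ with multiplier
$\la=\la(t)$. Suppose that $\om=\la(t_0)$ is a primitive $q$-th root of unity
and that $F_{t_0}$ has exactly $q$ attracting petals. Remove the non-resonant
terms of degree at most $2q$ and rescale. This gives a coordinate $z$,
holomorphic in $t$, in which
$$
F_t(z)=\la z\left(1+z^q/q+O(z^{2q})\right)
$$
uniformly for $t$ near $t_0$. From now on, $F_t^{-1}$ is the local inverse
fixing $0$. Set $\Lambda=\la^q$ and $W=-z^{-q}$. Given $z$, we write $W_n$ for
$W(F_t^n(z))$. Then
\begin{equation}\label{eq:step}
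\begin{gathered}
W_1=\Lambda^{-1}(W_0+1)+O(1/|W_0|),\\
W_{-1}=\Lambda W_0-1+O(1/|W_0|),\qquad
\frac{dW_{-1}}{dW_0}=\Lambda+O(1/|W_0|^2).
\end{gathered}
\end{equation}
Fix $R$ such that, for $|W_0|\ge R$, these formulas hold with all error terms
smaller than $1/100$.

\begin{dfn}[Admissible parameters]
Fix $\eta\in(0,1)$. We call $\la$, and every $t$ near $t_0$ with this
multiplier, \emph{admissible} if
$$
\la=\om\exp\left(\frac{i/L-\eps}{q}\right),\quad\text{where}\quad
L>1,\quad L^{\eta-2}<\eps<2L^{\eta-2}.
$$
\end{dfn}

Admissible multipliers form an open subset of $\disk$, and they tend to $\om$
as $L\to\infty$. The map $W\mapsto\Lambda^{-1}(W+1)$ has the fixed point
$\si=1/(\Lambda-1)$, and $|\si|/L\to1$ as $L\to\infty$.

\begin{lem}\label{l:pert}
Fix $\kappa\in(0,1)$ and $R'>3R$. There is $C>0$ such that the following holds
for all admissible $t$ with sufficiently large $L$, and all $z$ with
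$3R\le|W_0|\le R'$.
\begin{enumerate}
\item If $|\arg W_0|\le3\pi/4$, then $W_n$ is defined for all $n\ge0$, and
$$
|W_n|\ge\min\{(|W_0|+n)/3,\ L^{\eta/2}\}.
$$
Moreover, $W_n\to\infty$, uniformly in $z$ and $t$ when $\la$ is fixed.
\item If $|\arg(-W_0)|\le3\pi/4$, then $W_{-n}$ is defined for all $n\ge0$ and
has the same lower bound. There is an integer $n_*=n_*(\la)$ such that
$|W_{-n}-\si|\le\kappa L/10$ for all $n\ge n_*$.
\item In the situation of $(2)$, for $0\le n\le1/\eps$, we have
$$
|W_{-n}-\si|\ge L/3,\qquad |(F_t^{-n})'(z)|\ge CL^{-1-1/q}.
$$
\end{enumerate}
\end{lem}

\begin{proof}
Set $\nu=\lfloor L/1000\rfloor$. By \eqref{eq:step}, in the region
$R\le|W|\le L/200$ a forward step differs from $+1$, and a backward step from
$-1$, by at most $1/40$.

We first claim that, for any orbit segment of at most $\nu$ points lying in
$\{|W|\ge R\}$,
\begin{equation}\label{eq:block}
\sum 1/|W_j|=O(\log L).
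\end{equation}
This is clear if the segment avoids $\{|W|\le L/400\}$. Otherwise the segment
lies in $\{|W|\le L/200\}$. Then the real parts of its points are monotone,
with gaps of at least $39/40$, and \eqref{eq:block} follows.

We treat (1) and (2) together, using the upper sign for (1) and the lower sign
for (2). The assumption on the argument gives
$|W_0\pm n|\ge(|W_0|+n)\sin(\pi/8)$. By induction, for $n\le\nu$,
\begin{equation}\label{eq:first}
|W_{\pm n}-(W_0\pm n)|\le n/40,\qquad |W_{\pm n}|\ge(|W_0|+n)/3.
\end{equation}

Set $r_j=|W_j-\si|$. By \eqref{eq:step},
\begin{equation}\label{eq:r}
r_{j\pm1}=e^{\pm\eps}r_j+O(1/|W_j|).
\end{equation}
Let $n\ge\nu$, and suppose that $|W_{\pm j}|\ge R$ and $r_{\pm j}\ge\kappa L/10$
for $0\le j<n$. Take logarithms in \eqref{eq:r}, add them up, and use
\eqref{eq:block} together with $r_0=|\si|+O(1)$. We obtain
\begin{equation}\label{eq:drift}
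\log\frac{r_{\pm n}}{|\si|}=\pm n\eps+O\left(\frac{n\log L}{L^2}\right)
=\pm n\eps(1+o(1)),
\end{equation}
where $o(1)\to0$ as $L\to\infty$, uniformly in $n$. Therefore,
\begin{equation}\label{eq:far}
|W_{\pm n}|\ge\bigl|r_{\pm n}-|\si|\bigr|\ge\tfrac12L\min\{n\eps,1\}\ge L^{\eta/2}.
\end{equation}
In case (1), the induction goes on forever, and $r_n\to\infty$ by
\eqref{eq:drift}. In case (2), it goes on until the orbit enters the disk
$\{|W-\si|\le\kappa L/10\}$, which takes $O(1/\eps)$ steps by \eqref{eq:drift}.
In this disk $|W|\ge L/2$, and the error in \eqref{eq:r} is $O(1/L)=o(\eps L)$.
Hence the backward orbit never leaves the disk. This proves (1) and (2).

Let $n\le1/\eps$. By \eqref{eq:first} and \eqref{eq:drift}, we have
$r_{-n}\ge L/3$ and $|W_{-n}|\le3L$. The sum of $|W_{-j}|^{-2}$ over $j<\nu$ is
bounded by \eqref{eq:first}. For $k\ge1$, the sum over those $j\le1/\eps$ for
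which $k\nu\le j<(k+1)\nu$ is $O(k^{-1}L^{-\eta}\log L)$, by \eqref{eq:block}
and \eqref{eq:far}. There are $O(L)$ such blocks, so the total sum is bounded.
Since $|\Lambda|^n\ge1/e$, formula \eqref{eq:step} shows that $|dW_{-n}/dW_0|$
is bounded away from zero. It remains to use $|dW/dz|=q|W|^{1+1/q}$.
\end{proof}

For $t=t_0$, the estimates \eqref{eq:first} hold for all $n\ge0$, since then
$\Lambda=1$.

\section{Proof of Theorem \ref{t:local}}\label{s:local}

Apply Subsection~\ref{ss:pert} to $F_t=f_t^p$ near $a(t)$, and set
$G_t=f_t^{pq}$. Points near $a(t)$ are identified with their coordinates $z$.
In particular, $a(t)=0$, and $w$ is the point $f_t^m(c(t))$. By
Definition~\ref{d:pc}(3), there are local coordinates
$$
t=(\la,w,u),\qquad t_0=(\om,0,0),
$$
where $u$ stands for the remaining $\dim_\C\Tc-2$ coordinates, if any. Fix
$\eta,\kappa\in(0,1)$. All the choices below that do not mention $L$ are made
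first, and $L$ is then taken sufficiently large.

\subsection{A path in the hyperbolic component}
Every point in the parabolic basin of the cycle of $a(t_0)$ is eventually mapped
to the open set $\{|\arg W|<\pi/4,\ |W|>3R\}$. By continuity and
Lemma~\ref{l:pert}(1), we obtain the following.

\begin{lem}\label{l:attr}
Let $K$ be a compact subset of the parabolic basin of the cycle of $a(t_0)$.
There is a neighborhood of $t_0$ such that, for all admissible $t$ in it with
large $L$, the set $K$ is attracted to the cycle of $a(t)$.
\end{lem}

Hence we may fix $\delta>0$ such that, for admissible $t$ with $|w|,|u|<\delta$
and large $L$, all critical points other than $c(t)$ lie in attracting basins.
For these $t$:

\smallskip
\noindent $(*)$ \emph{if $w$ is attracted to the cycle of $a(t)$, then $f_t$ is
hyperbolic.}
\smallskip

\noindent In particular, all parameters $(\la,0,u)$ with admissible $\la$, large
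$L$ and $|u|<\delta$ are hyperbolic. For fixed $\la$, they form a connected set
containing $X(\la)$. Thus they belong to $\Uc$.

Choose a point $b$ with $W(b)=iR_1$, where $R_1$ is large. Define a curve
$\ell_t$ by the formulas
$$
\ell_t(s)=(1-s)b+s\,G_t(b)\quad(0\le s\le1),\qquad \ell_t(s+1)=G_t(\ell_t(s)),
$$
using the local inverse of $G_t$ for negative $s$. Since
$G_t(b)/b=\Lambda(1+O(1/R_1))$, the segment $\ell_t([0,1])$ lies in
$\{|W-iR_1|\le R_1/10\}$. Both (1) and (2) of Lemma~\ref{l:pert} apply to its
points. If $R_1$ is large enough, then $\ell_t$ is defined on all of $\R$ and
satisfies $|\ell_t|\le\delta/2$. It is attracted to $0$, and each point
$\ell_t(s)$ is holomorphic in $t$.

\begin{lem}\label{l:path}
Fix an admissible $\la$ with large $L$, and fix $u$ with $|u|<\delta$. If
$t=(\la,w,u)$ satisfies $|w|<\delta$ and $w=\ell_t(s)$ for some $s\in\R$, then
$t\in\Uc$.
\end{lem}

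\begin{proof}
For each $s$, the map $w\mapsto\ell_{(\la,w,u)}(s)$ has a unique fixed point
$w(s)$ in $\{|w|<\delta\}$, and $w(s)$ is continuous in $s$. By $(*)$, all
parameters $(\la,w(s),u)$ are hyperbolic. By Lemma~\ref{l:pert}(1), they converge
to $(\la,0,u)\in\Uc$ as $s\to+\infty$.
\end{proof}

\subsection{A preimage of the parabolic point}
In this subsection $t=t_0$, and we omit the subscript. The curve $\ell$ is
defined for this parameter too. It lies in a component $A$ of the immediate
parabolic basin, and it tends to $0$ along a repelling direction as
$s\to-\infty$. By a \emph{tail} we mean the restriction of $\ell$ to a half-line
$(-\infty,s]$. The set $\{|\arg(-W)|<\pi/4,\ |W|>3R\}$ consists of $q$ sectors
in the $z$-plane, which we call \emph{repelling sectors}.

\begin{lem}\label{l:homocl}
There are positive integers $k$, $n_1$ and a compact path $\gamma$ in a repelling
sector with the following properties. The path goes from $\ell(-n_1)$ to a point
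$y$ with $G^k(y)=0$. It lies in $A$ except for $y$. A terminal part of $\gamma$,
with $y$ removed, is a lift of a tail under $G^k$.
\end{lem}

\begin{proof}
Let $P$ be the closure of the union of the forward orbits of all critical values
of $f$. It is infinite and forward invariant. By Definition~\ref{d:pc}(2), the
set $P\cap J(f)$ is finite, $P$ is discrete in $A$, and $P\sm\{0\}$ approaches
$0$ only along attracting directions. Hence some tail $\ell|_{(-\infty,-n]}$,
where $n$ is a positive integer, avoids $P$.

The proper map $G:A\to A$ has a critical point, so its degree is at least two.
Thus the tail has at least $2^j$ lifts to $A$ under $G^j$. Each lift converges to
a point of $G^{-j}(0)$. The only critical point of $f$ in $J(f)$ is $c$, which is
simple and not periodic. Hence at most two lifts converge to the same point. For
large $j$, some lift converges to a point outside $P$. Join $\ell(-n)$ to the
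other end of this lift by a path in $A\sm P$, and then follow the lift to its
limit point. This gives a compact path $\gamma_0$ disjoint from $P$.

Let $\gamma_i$ be the lift of $\gamma_0$ under $G^i$ that starts at $\ell(-n-i)$.
Cover $\gamma_0$ by a finite chain of disks disjoint from $P$. On each disk, the
corresponding branches of $G^{-i}$ omit $P$, so they form a normal family. Near
$\ell(-n)$ they are iterates of the local inverse and converge to $0$. It follows
that $\gamma_i\to0$ uniformly. In particular, for large $i$, the path
$\gamma_{i+1}$ is the image of $\gamma_i$ under the local inverse of $G$. None of
these paths contains $0$. By the Leau--Fatou flower theorem for the local
inverse, $\gamma_i$ lies in a repelling sector for large $i$. Take
$\gamma=\gamma_i$, $k=j+i$ and $n_1=n+i$.
\end{proof}

Shift the parameter $s$ on all curves $\ell_t$ by $n_1$, so that $\gamma$ starts
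at $\ell(0)$. Choose a Jordan domain $B\supset\gamma$ whose closure lies in the
repelling sector. Let $Q$ be a round disk centered at $0$ with
$\ol Q\cap\ol B=\varnothing$. We take $Q$ so small that the component of
$G^{-k}(\ol Q)$ containing $y$ lies in $B$ and contains no critical point of
$G^k$ except possibly $y$.

For $t$ near $t_0$, the corresponding component $Q'_t$ of $G_t^{-k}(Q)$ lies in a
fixed compact subset of $B$. The map $G_t^k:Q'_t\to Q$ has degree one or two. It
has degree two only if the orbit of $y$ passes through $c$. In that case its
critical value is $F_t^l(w)$, for some $l\ge0$ independent of $t$.

\subsection{A Cantor set and the paths leading to it}
By Lemma~\ref{l:pert}(2), there is $n_0$ independent of $L$ such that
\begin{equation}\label{eq:n0}
G_t^{-n}(B)\subset Q\quad(n\ge n_0),\qquad \ell_t(s)\in Q\quad(s\le-n_0).
\end{equation}
This holds for $t=t_0$ and for admissible $t$ with large $L$. Here and below,
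$G_t^{-n}$ on $B$ is the iterate of the local inverse. Increasing $n_0$, we may
assume that the terminal part of $\gamma$ contains a point $b'\in Q'_{t_0}$ lying
over $\ell(-n_0)$.

For $t$ near $t_0$, set $b_t=\ell_t(0)$. Let $b'_t$ be the solution of
$G_t^k(b'_t)=\ell_t(-n_0)$ close to $b'$. Cut $\gamma$ at $b'$, and add to it an
affine function of its parameter so that it joins $b_t$ to $b'_t$. Call the
resulting path $\gamma_t$. It is holomorphic in $t$, and it stays in a compact
subset of $A\cap B$ for $t$ near $t_0$.

Now fix an admissible $\la$ with large $L$, and fix $u$ with $|u|<1/L$. Only $w$
varies, and we use it as a subscript in place of $t$. The set
$\{z\,|\,|W(z)-\si|<L/10\}$ has $q$ components. By Lemma~\ref{l:pert}(2) and
connectedness, one of them, say $\Delta$, contains $G_w^{-n_*}(B)$ for all
$|w|<\delta$. The coordinate $\xi=10(W-\si)/L$ identifies $\Delta$ with $\disk$,
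and
\begin{equation}\label{eq:kappa}
G_w^{-n_*}(B)\subset\{|\xi|\le\kappa\}.
\end{equation}
From now on $w\in\Delta$. Then $|w|=O(L^{-1/q})$, so $t$ is as close to $t_0$ as
we wish. By Lemma~\ref{l:attr}, the path $\gamma_w$ is attracted to the cycle
of $0$.

Set $M=\lfloor1/(2qn_0\eps)\rfloor$. By Lemma~\ref{l:pert}(3), the curve
$\ell_w([-Mn_0,-n_0])$ and the domains $G_w^{-jn_0}(B)$ with $1\le j\le M$ lie in
$\{|W-\si|\ge L/3\}$. On the other hand, the point $F_w^l(w)$ satisfies
$|W-\si|<L/5$ by \eqref{eq:r}. Thus these sets contain no critical value of
$G_w^k:Q'_w\to Q$.

Lift $\ell_w|_{[-jn_0,-n_0]}$ to $Q'_w$, starting at $b'_w$. Let $\Gamma_{j,w}$
be the path $\gamma_w$ followed by this lift. Its endpoint lies over
$\ell_w(-jn_0)=G_w^{-jn_0}(b_w)$. Hence there is a unique univalent map
$\vp_{j,w}:B\to Q'_w$ that sends $b_w$ to this endpoint and satisfies
$$
G_w^k\circ\vp_{j,w}=G_w^{-jn_0}.
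$$
Both $\Gamma_{j,w}$ and $\vp_{j,w}$ depend holomorphically on $w\in\Delta$. By
construction:

\smallskip
\noindent $(**)$ \emph{the path $\Gamma_{j,w}$ joins $b_w$ to $\vp_{j,w}(b_w)$
inside $B$, and all its points are attracted to the cycle of $0$.}
\smallskip

By \eqref{eq:n0}, and since $Q\cap B=\varnothing$, the domains $G_w^{-jn_0}(B)$
are pairwise disjoint. Hence so are the domains $\vp_{j,w}(B)$. Let
$x_w(\mathbf j)$ be the points given by Lemma~\ref{l:ifs}. They are holomorphic
in $w$. They belong to $J(f_w)$, because periodic sequences give repelling
periodic points, and periodic sequences are dense.

The derivative of $G_w^k$ on $Q'_w$ is bounded independently of $L$. By
Lemma~\ref{l:pert}(3), we have $|\vp'_{j,w}|\ge C'L^{-1-1/q}$ with $C'>0$
independent of $L$. The number $M$ is comparable with $L^{2-\eta}$. By
Lemma~\ref{l:ifs},
\begin{equation}\label{eq:dim}
\hd\{x_w(\mathbf j)\}_{\mathbf j}\ge\frac{(2-\eta)q}{q+1}-o(1)
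\quad\text{as }L\to\infty.
\end{equation}

\subsection{Transfer to the parameter space}
Let $x:\Delta\to B$ be any holomorphic function. By \eqref{eq:kappa}, the equation
$$
w=G_w^{-n_*}(x(w))
$$
has a unique solution in $\Delta$. Denote the corresponding parameter $(\la,w,u)$
by $[x]$. It depends continuously on $x$.

\begin{lem}\label{l:bd}
For every sequence $\mathbf j$, the parameter $[x(\mathbf j)]$ defined by the
function $w\mapsto x_w(\mathbf j)$ belongs to $\bd(\Uc)$.
\end{lem}

\begin{proof}
Set $\Phi_{n,w}=\vp_{j_1,w}\circ\dots\circ\vp_{j_n,w}$ and
$x_n(w)=\Phi_{n,w}(b_w)$, where $\Phi_{0,w}$ is the identity. The parameter
$[x_0]$ satisfies $w=\ell_w(-n_*)$. By Lemma~\ref{l:path}, it belongs to $\Uc$.

The functions $w\mapsto\Phi_{n,w}(\Gamma_{j_{n+1},w}(s))$ form a path from $x_n$
to $x_{n+1}$ in the space of holomorphic maps $\Delta\to B$. By $(**)$, the value
of each of them at $w$ is attracted to the cycle of $0$ under $f_w$. By $(*)$, we
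obtain a path of hyperbolic parameters from $[x_n]$ to $[x_{n+1}]$. Hence
$[x_n]\in\Uc$ for all $n$.

The bounded functions $x_n$ converge to $x(\mathbf j)$, so
$[x(\mathbf j)]\in\ol\Uc$. For this parameter, the critical point $c$ lies in the
Julia set. Thus $[x(\mathbf j)]\notin\Uc$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
Apply Lemma~\ref{l:transfer} to the functions
$w\mapsto G_w^{-n_*}(x_w(\mathbf j))$, written in the coordinate $\xi$. Their
graphs are disjoint, since $G_w^{-n_*}$ is univalent. By \eqref{eq:dim} and
Lemma~\ref{l:bd},
$$
\hd\{w\in\Delta\,|\,(\la,w,u)\in\bd(\Uc)\}\ge
\frac{1-\kappa}{1+\kappa}\cdot\frac{(2-\eta)q}{q+1}-o(1).
$$
This holds for all $(\la,u)$ such that $\la$ is admissible, $L>L_0$ and $|u|<1/L$,
provided that $L_0$ is large. These pairs form a nonempty open set. As
$L_0\to\infty$, all the parameters involved converge to $t_0$. By
Lemma~\ref{l:slices},
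$$
\hd(\bd(\Uc),t_0)\ge2\dim_\C\Tc-2+
\frac{1-\kappa}{1+\kappa}\cdot\frac{(2-\eta)q}{q+1}.
$$
Let $\eta$ and $\kappa$ tend to zero.
\end{proof}

\section{Existence of capture curves}\label{s:curves}

In this section we construct parabolic captures and prove Theorems A and B. We
use quasiconformal surgery, for which we refer to \cite{bf14}. We also use two
classical facts \cite[Sections 8 and 10]{mil06}. First, an attracting cycle with
nonzero multiplier attracts an infinite critical orbit. More precisely, the
linearizing parameterization of its first return map extends univalently to a
maximal round disk and continuously to the closure of this disk, and the image of
the boundary circle contains a critical point of the return map. Second, every
cycle of attracting petals attracts an infinite critical orbit.

\subsection{Capturing a critical point}
The next lemma extends \cite[Lemma 6.2]{bcot}, where a single critical value is
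moved inside a strictly preperiodic Fatou component. We have to move critical
values inside periodic components as well, and these may be infinitely connected.

\begin{lem}\label{l:pin}
Let $\Uc$ be a hyperbolic component of $\rat_d$ whose maps have $s<2d-2$
attracting cycles. There is a map $f_*\in\Uc$ with simple critical points and
without superattracting cycles, and there are distinct critical points
$c,c_1,\dots,c_s$ of $f_*$, such that:
\begin{enumerate}
\item the orbits of $c_1,\dots,c_s$ are infinite;
\item the orbit of $c$ lands on an attracting cycle;
\item the orbit of any other critical point meets the orbit of some $c_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $f\in\Uc$ whose critical points are simple and have infinite pairwise
disjoint orbits. A generic map has this property.

\emph{A trap around one cycle.} Consider an attracting cycle of period $p$ and
multiplier $\la$; note that $\la\ne0$. For a suitable point $a$ of the cycle, there
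is a continuous map $\psi$ on $\ol\disk$, univalent on $\disk$, such that
$$
\psi(0)=a,\qquad f^p(\psi(z))=\psi(\la z),
$$
and $\psi(1)$ is a critical point of $f$. Indeed, take the maximal linearization
at any point of the cycle and compose it with an iterate of $f$. Call $\psi(1)$ and
its image $v$ \emph{principal}.

For $\tau\in\R$, let $S$ be the spiral $\{r^{1+i\tau}\,|\,0<r\le1\}\cup\{0\}$. Set
$$
T^j=f^j\circ\psi\Big(\bigcup_{n\ge0}\la^nS\Big),\qquad 1\le j\le p.
$$
These compact sets lie in distinct Fatou components. For $j<p$, the map $f$ takes
$T^j$ homeomorphically onto $T^{j+1}$. A point of $\disk\sm\{0\}$ lies on $S$ for
only countably many $\tau$. Hence we can choose $\tau$ so that $v\in T^1$ is the
only critical value in $T^1\cup\dots\cup T^p$.

The homeomorphism $z\mapsto z|z|^{-i\tau}$ conjugates the multiplication by $\la$
to a multiplication by a number of the same modulus. It turns
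$\bigcup_{n\ge1}\la^nS$ into a star-shaped set. A Euclidean $\rho$-neighborhood of
this set is a Jordan domain, and it is mapped compactly into itself. Thus, for
small $\rho$, we obtain a Jordan domain $D^p$ with
$$
T^p\subset D^p,\qquad \ol{D^p}\subset\psi(\disk),\qquad f^p(\ol{D^p})\subset D^p.
$$
If $\rho$ is small enough, then $D^p$ pulls back univalently to Jordan domains
$D^j\supset T^j$, where $1\le j<p$, and $v$ is the only critical value in
$\ol{D^1}\cup\dots\cup\ol{D^p}$. We choose $\rho$ so that, in addition, no critical
orbit meets the boundaries of these domains.

Let $E$ be the component of $f^{-1}(D^1)$ containing $a$. It contains $\ol{D^p}$
and $\psi(S)$, hence also the critical point $\psi(1)$. So $E$ contains a preimage
of $f(a)$ other than $a$. Since $f$ is injective on $\psi(\disk)$, this preimage
lies in the connected open set $E\sm\ol{D^p}$.

\emph{Levels.} Let $D$ be the union of all domains $D^j$ over all attracting cycles.
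Then $f(D)\subset D$. Set
$$
Y_1=f^{-1}(D)\sm\ol D,\qquad Y_{n+1}=f^{-1}(Y_n).
$$
These open sets are pairwise disjoint. Every non-principal critical value lies in one
of them. A component of $Y_1$ is either one of the sets $E\sm\ol{D^p}$ or an entire
component of $f^{-1}(D)$. In both cases it contains a preimage of an attracting
periodic point.

\emph{Surgery.} Let $h$ be a diffeomorphism of the sphere joined to the identity by a
smooth isotopy $h_\theta$, $0\le\theta\le1$, with compact support in
$Y_1\cup\dots\cup Y_N$ for some $N$. The map $g=h\circ f$ equals $f$ on $f^{-1}(D)$.
It takes each component of $Y_{n+1}$ onto a component of $Y_n$. Thus each component
of $Y_n$ contains a point that $g^n$ maps to an attracting periodic point. The
principal critical orbits accumulate at all attracting periodic points, and $g^n$ is
open. Hence the component also contains infinitely many points that $g^n$ maps into
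principal critical orbits.

The map $g^n|_{Y_n}$ depends only on the restriction of $h$ to
$Y_1\cup\dots\cup Y_{n-1}$. Moreover, distinct points of a domain can be moved to any
other distinct points by a compactly supported isotopy. Choose a non-principal
critical point $c$; it exists since $s<2d-2$. Define $h$ successively on
$Y_1,Y_2,\dots$ so that $h(f(c))$ is eventually mapped by $g$ to an attracting cycle,
while the $h$-images of all other non-principal critical values are eventually mapped
into principal critical orbits.

Each orbit of $h_\theta\circ f$ visits each $Y_n$ at most once. Pull back the standard
conformal structure from $D$ to $\bigcup Y_n$, and keep the standard structure
elsewhere. This gives an invariant structure with uniformly bounded dilatation. By the
Measurable Riemann Mapping Theorem, the maps $h_\theta\circ f$ are conjugate to
rational maps that depend continuously on $\theta$ and start at $f$. All their critical
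orbits converge to attracting cycles. Hence they belong to $\Uc$. Let $f_*$ be the map
obtained for $\theta=1$, and let $c_1,\dots,c_s$ be its principal critical points.
\end{proof}

\begin{lem}\label{l:rank}
Let $f$ be a hyperbolic rational map, and let $a$ be an attracting periodic point with
multiplier $\la\ne0$. Suppose that $c$ is a simple critical point, $f^m(c)=a$, and the
orbit of $f(c)$ contains no critical points. For maps near $f$, define $\la$ and $w$ as
in Definition~\ref{d:pc}. There are two holomorphic disks through $f$ with the
following properties.
\begin{enumerate}
\item The first disk consists of quasiconformal conjugates of $f$. Along it, $w=0$, the
multipliers of the other attracting cycles are constant, and $d\la\ne0$.
\item Along the second disk, $\la$ is constant, and $dw\ne0$ at $f$.
\end{enumerate}
In particular, $d\la$ and $dw$ are independent at $f$. If $f\in\Fc$ and $a=0$, then both
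disks can be chosen in $\Fc$.
\end{lem}

\begin{proof}
The first disk is the usual deformation of the multiplier supported in the basin of the
cycle of $a$, see \cite{bf14}.

To obtain the second disk, choose a small disk $V$ around $v=f(c)$. Let $V'$ be the
component of $f^{-1}(V)$ containing $c$. Since $c$ is not periodic, we may assume that
the forward orbits of $V$ and of a neighborhood of $a$ avoid $V'$. In a chart on $V$, set
$h_\tau(z)=z+\tau\chi(z)$, where $\chi$ is a smooth function with compact support in $V$
that equals $1$ near $v$. For small $\tau\in\C$, replace $f$ with $h_\tau\circ f$ on $V'$.

Orbits pass through $V'$ at most once. Hence a quasiconformal map $\Psi_\tau$ conjugates
the new map to a rational map $f_\tau$. We may take $\Psi_\tau$ holomorphic in $\tau$ and
conformal near $a$, with $\Psi_0=\mathrm{id}$. Near $a$ we have
$f_\tau=\Psi_\tau\circ f\circ\Psi_\tau^{-1}$. Thus $f_\tau$ is holomorphic in $\tau$, and
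$\la$ is constant. Finally,
$$
w(f_\tau)=\Psi_\tau(f^{m-1}(v+\tau))-\Psi_\tau(a)
$$
has the derivative $(f^{m-1})'(v)\ne0$ at $\tau=0$. Both deformations preserve a totally
invariant point at infinity, which gives the last claim.
\end{proof}

\subsection{Following the curve}

\begin{proof}[Proof of Theorem B]
Let $f_*$ be as in Lemma~\ref{l:pin}. Choose one point $a_j$ in each attracting cycle of
$f_*$, where $1\le j\le s$. Number them so that $f_*^m(c)=a_1$ for some minimal $m$. All
critical points but $c$ have infinite orbits, so Lemma~\ref{l:rank} applies to $f_*$.

Let $\Mc$ be the space of rational maps of degree $d$ with the following markings:
$2d-2$ distinct critical points, and $s$ periodic points $a_j$ that lie in distinct
cycles, have the same exact periods as for $f_*$, and have multipliers different from
$1$. This is a smooth quasi-projective variety. Its projection to $\rat_d$ is a local
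biholomorphism, which we omit from the notation. Let $\la$ be the multiplier of $a_1$.

Define a subvariety $\Yc\subset\Mc$ by the following conditions, all of which hold for
$f_*$:
\begin{itemize}
\item $f^m(c)=a_1$;
\item each critical point $c'\notin\{c,c_1,\dots,c_s\}$ satisfies a fixed relation of the
form $f^k(c')=f^l(c_j)$;
\item the multipliers of $a_2,\dots,a_s$ are the same as for $f_*$.
\end{itemize}

Suppose that $f\in\Yc$ and $0<|\la(f)|<1$. Each of the $s$ marked cycles attracts an
infinite critical orbit. Hence it attracts one of the $s$ points $c_j$. It follows that
all points $c_j$, and thus all critical points, are attracted to these cycles. So $f$ is
hyperbolic.

Suppose now that $f\in\Yc$ and $\la(f)$ is a primitive $q$-th root of unity, where
$q\ge2$. The same count shows that there is only one cycle of attracting petals at the
cycle of $a_1$. It also shows that all critical points but $c$ lie in the basins of the
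marked cycles. Thus conditions (1) and (2) of Definition~\ref{d:pc} hold, provided that
$m$ is minimal for $f$.

By Lemma~\ref{l:rank}(1), the function $\la$ is non-constant on some irreducible
component of $\Yc$ containing $f_*$. Choose an irreducible algebraic curve
$\Xc\subset\Yc$ through $f_*$ on which $\la$ is non-constant. The independence of $d\la$
and $dw$ on $\Mc$ and the minimality of $m$ are Zariski open conditions on $\Xc$, and
they hold at $f_*$. Hence there is a finite set $\Sigma\subset\C$ containing $0$ such
that
$$
\la:\Xc\sm\la^{-1}(\Sigma)\to\C\sm\Sigma
$$
is a finite unbranched covering, and both conditions hold at all points of its domain.

Let $\om\in\uc\sm\Sigma$. Take a point of $\Xc\cap\Uc$ near $f_*$ whose multiplier is not
in $\Sigma$. Join this multiplier to $\om$ by a path that lies in $\disk\sm\Sigma$ except
for its endpoint, and lift the path to $\Xc$. Except for its endpoint, the lift consists
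of hyperbolic maps, so it stays in $\Uc$. We obtain a holomorphic section $X(\la)$ of the
covering over a small round disk centered at $\om$, with $X(\la)\in\Uc$ for $|\la|<1$.
The map $f=X(\om)$ belongs to $\bd(\Uc)$ and satisfies claim (1) of the theorem.

If $\om'$ is a root of unity of order $q\ge2$ in this disk, then $X(\om')$ is a parabolic
capture of order $q$ for $\Uc$. By Theorem~\ref{t:local},
$$
\hd(\bd(\Uc),X(\om'))\ge4d+2-\frac2{q+1}.
$$
Let $\om'\to\om$ with $q\to\infty$. This proves claim (2).
\end{proof}

\begin{proof}[Proof of Theorem A]
Case (2) follows from Theorem B. Let $\Uc$ be of disjoint type, and let $f_n\in\Uc$
converge to $f\in\bd(\Uc)$. After passing to a subsequence, the $2d-2$ attracting cycles
of $f_n$ converge to non-repelling cycles of $f$. If all the limits were attracting, then
they would be distinct, and $f$ would be hyperbolic. So $f$ has an indifferent cycle,
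whose period is bounded in terms of $\Uc$. Such maps form a semi-algebraic set with empty
interior. Hence $\hd\bd(\Uc)\le4d+1$. The opposite inequality holds because $\bd(\Uc)$
separates $\Uc$ from the other hyperbolic components in the connected manifold $\rat_d$.
\end{proof}

\section{Central IS-capture polynomials}

\begin{proof}[Proof of Theorem C]
Let $f^m(c)=0$, where $c$ is critical and $m$ is minimal. Set $\la_0=f'(0)$. A polynomial
with an irrationally indifferent fixed point has an infinite bounded critical orbit
\cite[Section 11]{mil06}. Hence $c$ is simple, and its orbit does not contain the other
critical point. Both properties persist along the curve $\{w=0\}$ near $f$, where
$w(g)=g^m(c(g))$. Let $\Xc$ be a local irreducible branch of this curve at $f$.

The function $\la$ is non-constant on $\Xc$. Otherwise, by algebraicity, every polynomial
$\la_0z+bz^2+z^3$ would have a critical point mapped to $0$ in $m$ steps. Its other
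critical orbit would be bounded as well. The entire line $\{\la=\la_0\}$ would then lie
in the connectedness locus, which is compact.

Parameterize $\Xc$ by a small complex number $\zeta$ so that $\la=\la_0\exp(\zeta^k)$ for
some $k\ge1$. Let $\Omega$ be one of the $k$ sectors in which $|\la|<1$. For $g\in\Omega$,
one critical orbit lands at $0$, so the other one converges to $0$. Thus $\Omega$ lies in
a bounded hyperbolic component whose boundary contains $f$. By the uniqueness in
\cite[Theorem A]{bcot}, we have $\Omega\subset\Uc$.

By Lemma~\ref{l:rank}, the form $d\la\wedge dw$ does not vanish at the points of $\Omega$.
Hence it does not vanish at any point of $\Xc$ with small $\zeta\ne0$. Consider such a
point on a side of $\Omega$ at which $\la$ is a root of unity of order $q\ge2$. Since $c$
is preperiodic, there is only one cycle of petals, and it attracts the other critical
point. So this point is a parabolic capture of order $q$ for $\Uc$. By
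Theorem~\ref{t:local}, the local dimension of $\bd(\Uc)$ there is at least $4-2/(q+1)$.
Such points converge to $f$ with $q\to\infty$, which proves the theorem.
\end{proof}

\end{document}
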